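\documentclass[12pt,reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\MF}{\mathcal{MF}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\SL}{\operatorname{SL}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\lra}{\longrightarrow}

\begin{document}

\title{The value of the Hubbard-Masur constant}
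\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a compact Riemann surface of genus $g$ with $n$ marked points, and consider the measured foliations of extremal length at most one. We use periods of spectral curves and pluripotential theory to show that this set has Thurston measure $2^g(\pi/4)^N/N!$, where $N=3g-3+n$. It follows that the leading coefficient in the lattice point theorem for Teichm\"uller space \cite{ABEM} is rational. We also obtain an explicit lower bound for the growth of simple multi-geodesics on every hyperbolic surface, which in large genus is sharp up to an exponential factor.
\end{abstract}

\maketitle

\section{Introduction}

The work of Hubbard and Masur \cite{HM} and of Kerckhoff \cite{Ker} made extremal length the main link between the conformal geometry of a surface and the piecewise-linear geometry of its space $\MF$ of measured foliations. Let $X$ be a compact Riemann surface of genus $g$ with $n$ marked points, and put $N=3g-3+n$. The space $\MF$ has real dimension $2N$. It carries (i) the Thurston measure $\mu$, defined topologically by counting multicurves, and (ii) the extremal length function $\Ext_X$, which depends on the complex structure. Together these define a volume
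\begin{equation}\label{lambda}
\Lambda(X)=\mu\big\{F\in\MF:\Ext_X(F)\leq 1\big\}.
\end{equation}

This quantity was introduced by Athreya, Bufetov, Eskin and Mirzakhani \cite{ABEM}, who called it the Hubbard-Masur function. Dumas and Mirzakhani \cite[Theorem 5.10]{Dumas} proved that it is independent of $X$, and it is now known as the Hubbard-Masur constant. Their argument shows that a derivative vanishes, and does not determine the value, which appears as an unevaluated constant in the later literature \cite{AH2,AC,SZ}. As far as we are aware it was known only for $N=1$, where extremal length is a quadratic form in two variables.

In this paper we evaluate it for all $g$ and $n$. Our main result, Theorem \ref{main}, is the formula
\begin{equation}\label{formula}
\Lambda(X)=\Lambda_{g,n}:=\frac{2^g}{N!}\Big(\frac{\pi}{4}\Big)^N=\frac{\pi^{3g-3+n}}{2^{5g-6+2n}\,(3g-3+n)!}.
\end{equation}
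For example, on any closed Riemann surface of genus two, the number of multicurves of extremal length at most $L$ is asymptotic to $\pi^3L^3/96$.

\subsection{Lattice points and simple geodesics}

Suppose that $n=0$. It is proved in \cite{ABEM} that the number of points of a mapping class group orbit in a Teichm\"uller ball of radius $R$ is asymptotic to a multiple of $e^{(6g-6)R}$. The coefficient involves two quantities: a Masur-Veech volume and the square of \eqref{lambda}. The first can be computed from intersection numbers on moduli spaces of curves \cite{DGZZ,Mir2}, and \eqref{formula} supplies the second. The powers of $\pi$ cancel, so the coefficient is a rational number (Corollary \ref{rational}), just as it is for $\SL_2(\bZ)$ acting on the hyperbolic plane.

Replacing extremal length by hyperbolic length in \eqref{lambda} gives Mirzakhani's function $B(X)$, which controls the growth of simple closed geodesics on $X$. Her estimates for it \cite{Mir1} involve unspecified constants depending on the genus. Formula \eqref{formula} implies that every closed hyperbolic surface satisfies
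\begin{equation}\label{Bintro}
B(X)\geq \frac{1}{2^{11g-12}\,(3g-3)!\,(g-1)^{3g-3}}.
\end{equation}
This is close to the truth. Comparing it with the known mean value of $B$, we show in Corollary \ref{large} that for a Weil-Petersson random surface of large genus
\begin{equation*}
0.267<g\cdot B(X)^{1/(6g-6)}<0.305
\end{equation*}
with probability tending to one. There are similar lower bounds for arbitrary Riemannian metrics in terms of their area (Theorem \ref{metrics}), and for filling geodesic currents in terms of their self-intersection number (Theorem \ref{currents}).

\subsection{Summary of the argument}

The Hubbard-Masur theorem identifies $\MF$ with the complex vector space $Q(X)$ of quadratic differentials on $X$, and turns extremal length into the $L^1$ norm. A general differential $q$ defines a spectral curve $\Sigma\to X$ on which it has a square-root $\lambda$. The real parts of the periods of $\lambda$ are local co-ordinates on $Q(X)$. In these co-ordinates the multicurves form a lattice, whose covolume can be read off from the intersection form of $\Sigma$.

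Since $X$ is fixed, the variations of $\lambda$ are holomorphic 1-forms, and so span a Lagrangian subspace of the anti-invariant cohomology of $\Sigma$. It follows that the $L^1$ norm is a K\"ahler potential for the intersection form. This K\"ahler structure is due to Dumas \cite[Section 5]{Dumas}, building on Douady and Hubbard \cite{DH}. We derive it again below, because we need to allow marked points and to keep track of every factor of two.

The Thurston measure is thus a known multiple of the complex Monge-Amp\`ere measure of a norm. The new step is to observe that the Monge-Amp\`ere mass of the unit ball is the same for the $L^1$ norm as for a Euclidean one. For smooth norms this is an instance of the principle, familiar from Sasakian geometry \cite{MSY}, that the volume of a K\"ahler cone depends only on its scaling action. Our norm fails to be smooth along the discriminant, and we use Bedford-Taylor theory to see that no mass is lost there.

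\subsection*{Plan of the paper}
Section \ref{foliations} lists the facts about measured foliations that we shall use. In Section \ref{periods} we study the periods of spectral curves over a fixed Riemann surface, and express the Thurston measure as a Monge-Amp\`ere measure. Its mass is computed in Section \ref{volume}, which contains the proof of \eqref{formula} and the application to lattice points. The lower bounds for other length functions are proved in Section \ref{bounds}.

\subsection*{Conventions and notation}
Throughout, $S$ is a closed oriented surface of genus $g$, and $P\subset S$ is a set of $n$ points, with $N=3g-3+n\geq 1$. The letter $X$ denotes $S$ equipped with a complex structure. We write $Q(X)=H^0(X,\omega_X^{\otimes 2}(P))$, a vector space of dimension $N$. It has the norm $\|q\|=\int_X|q|$, where $|q|=|f|\,dx\,dy$ if $q=f\,dz^2$.

We put $d^c=i(\bar\partial-\partial)$, so that $dd^c=2i\partial\bar\partial$. The Liouville measure of a symplectic form $\omega$ in real dimension $2N$ is $|\omega^N|/N!$. The covolume of a lattice in a symplectic vector space is taken with respect to this measure, and is the square-root of the determinant of the Gram matrix of a basis.

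\section{Measured foliations}\label{foliations}

This section contains only standard material. Its purpose is to fix the normalisation of the Thurston measure and to state the results that we quote.

\subsection{The Thurston measure}

By a multicurve we mean a finite sum $\gamma=\sum a_i\gamma_i$ with positive integer coefficients. Here the $\gamma_i$ are distinct isotopy classes of disjoint simple closed curves in $S\setminus P$, none of which bounds a disc containing fewer than two points of $P$. Multicurves form the set $\MF(\bZ)$ of non-zero integral points for the piecewise-linear structure on $\MF$ defined by train tracks \cite{PH}. The Thurston measure is the limit
\begin{equation}\label{thurston}
\mu=\lim_{L\to\infty}\frac{1}{L^{2N}}\sum_{\gamma\in\MF(\bZ)}\delta_{\gamma/L},
\end{equation}
where convergence is tested against compactly supported continuous functions. This is the normalisation used in \cite{Mir1}. Rescaling a set by $t>0$ multiplies its measure by $t^{2N}$.

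Suppose that $f\colon\MF\to\bR$ is continuous, homogeneous of degree one, and positive away from the origin. The set $\{f\leq 1\}$ is compact, and by homogeneity its boundary has measure zero. Hence
\begin{equation}\label{count}
\mu\{f\leq 1\}=\lim_{L\to\infty}\frac{\#\{\gamma\in\MF(\bZ):f(\gamma)\leq L\}}{L^{2N}}.
\end{equation}

\subsection{The Hubbard-Masur map}

A differential $q\in Q(X)$ defines a measured foliation $F(q)$, whose leaves are tangent to the kernel of $\Re\sqrt q$, and whose transverse measure is $|\Re\sqrt q|$. Thus $F(t^2q)=tF(q)$ for $t>0$. By a cylinder of $q$ we mean an open annulus in $X$ which is a union of closed leaves and contains no zeroes or marked points. Its width is its total transverse measure.

Let $Q^0(X)\subset Q(X)$ be the set of differentials which have simple zeroes, and have a pole at every point of $P$. If $(g,n)\neq(1,1)$ then the line bundle $\omega_X^{\otimes2}(P)$ has degree at least $2g$, so it has no base-points. By Bertini's theorem the complement $\Delta=Q(X)\setminus Q^0(X)$ is then a proper closed algebraic subset, which is invariant under rescaling.

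We shall use the following four facts.
\begin{itemize}
\item[(F1)] The map $F\colon Q(X)\to\MF$ is a homeomorphism \cite{Gar,HM}.

\item[(F2)] The foliation $F(q)$ is a multicurve precisely if $X$ is the union of the closures of finitely many disjoint cylinders of $q$ of integer width. In this case $F(q)$ is the sum of their core curves weighted by their widths \cite{HM,Str}.

\item[(F3)] The extremal length of simple closed curves extends to a continuous function $\Ext_X$ on $\MF$ which is homogeneous of degree two, and $\Ext_X(F(q))=\|q\|$ \cite{Gar,Ker}.

\item[(F4)] If $(g,n)\neq(1,1)$ then $\mu(F(\Delta))=0$.
\end{itemize}
The last of these expresses the fact that almost every measured foliation has no saddle connections, has a one-pronged singularity at each point of $P$, and has only three-pronged singularities elsewhere. The remaining foliations are carried by countably many train tracks whose cones of weights have dimension less than $2N$. See \cite{Mas,PH}.

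\section{Periods on a fixed Riemann surface}\label{periods}

In this section we assume that $(g,n)\neq(1,1)$, and compute the pullback of the Thurston measure to $Q^0(X)$. We use the usual period co-ordinates on the space of pairs $(X,q)$, restricted to the Lagrangian submanifold on which $X$ is constant. For $n=0$ the relevant lattice and tangent spaces are described in \cite[Sections 3 and 8.2]{Bri}.

\subsection{The spectral curve}

Take $q\in Q^0(X)$. It has $4g-4+n$ simple zeroes and $n$ simple poles. Let $p\colon\Sigma\to X$ be the smooth double cover on which $p^*(q)$ is the square of a holomorphic 1-form $\lambda$. We write $\sigma$ for the covering involution, so that $\sigma^*(\lambda)=-\lambda$. The fixed locus $R\subset\Sigma$ of $\sigma$ is the inverse image of the zeroes and poles of $q$. It is non-empty, and contains all the zeroes of $\lambda$.

The surface $\Sigma$ is connected and has genus $g+N$. Denoting anti-invariant parts by a minus sign, the real vector space
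\begin{equation*}
H=H^1(\Sigma,\bR)^-
\end{equation*}
therefore has dimension $2N$. It is symplectic for the form $\langle a,b\rangle=\int_\Sigma a\wedge b$.

\begin{lemma}\label{homology}
\begin{itemize}
\item[(i)] The group $H_1(\Sigma,\bZ)^-$ is generated by the cycles $c-\sigma(c)$, where $c$ is a path in $\Sigma$ with endpoints in $R$.
\item[(ii)] The intersection form on $H_1(\Sigma,\bZ)^-$ has determinant $2^{2g}$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose a cell decomposition of $X$ with vertex set $p(R)$, and lift it to $\Sigma$. Each vertex has one lift, and every other cell has two, which are exchanged by $\sigma$. The map $p_*$ on cellular chains is surjective. Its kernel $K$ vanishes in degree zero, and is generated in degree one by the cycles $c-\sigma(c)$ with $c$ an edge. The long exact sequence in homology gives
\begin{equation*}
H_1(K)\lra H_1(\Sigma,\bZ)\stackrel{p_*}{\lra}H_1(X,\bZ)\lra 0.
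\end{equation*}
So $\ker(p_*)$ is generated by these cycles, and in particular is anti-invariant. Conversely, an anti-invariant class $\gamma$ satisfies $2p_*(\gamma)=0$, and hence $p_*(\gamma)=0$. This proves (i).

Since $p_*$ is surjective, the sublattice $M=p^*H^1(X,\bZ)$ of $H^1(\Sigma,\bZ)$ is primitive. The intersection form on $M$ is twice a unimodular form of rank $2g$, so has determinant $2^{2g}$. Poincar\'e duality identifies $\ker(p_*)$ with the orthogonal complement $M^\perp$. Because $H^1(\Sigma,\bZ)$ is unimodular, the determinants of $M$ and $M^\perp$ are both equal to the index of $M\oplus M^\perp$. This proves (ii).
\end{proof}

\subsection{Multicurves as lattice points}

Consider the lattice
\begin{equation*}
\Gamma=\big\{a\in H: a(\gamma)\in2\bZ\text{ for all }\gamma\in H_1(\Sigma,\bZ)^-\big\}.
\end{equation*}
By Lemma \ref{homology}(ii) the dual of $H_1(\Sigma,\bZ)^-$ has covolume $2^{-g}$ in $H$. As $\Gamma$ is twice this dual lattice,
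\begin{equation}\label{covol}
\operatorname{covol}(\Gamma)=2^{2N-g}.
\end{equation}

\begin{lemma}\label{integral}
The foliation $F(q)$ is a multicurve precisely if $[\Re\lambda]\in\Gamma$.
\end{lemma}

\begin{proof}
The integral of $\lambda$ over $c-\sigma(c)$ is twice its integral over $c$. So by Lemma \ref{homology}(i), the condition $[\Re\lambda]\in\Gamma$ says that $\int_c\Re\lambda\in\bZ$ for every path $c$ with endpoints in $R$. Equivalently, there is a map
\begin{equation}\label{circle}
x\colon\Sigma\to\bR/\bZ,\qquad dx=\Re\lambda,\qquad x|_R=0.
\end{equation}

Suppose that $F(q)$ is a multicurve, and take cylinders as in (F2). Each lifts to two cylinders in $\Sigma$. On each of these $\Re\lambda$ has a primitive taking integer values at both ends. Modulo $\bZ$, these primitives extend to a continuous map $x$ which vanishes on the complementary graph, and this graph contains $R$. The difference between $x$ and a local primitive of $\Re\lambda$ is continuous, and is locally constant off the graph, so it is locally constant. Thus \eqref{circle} holds.

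Conversely, suppose given a map $x$ as in \eqref{circle}. Its critical points lie in $R$, so it is a proper submersion over the interval $(0,1)$. The inverse image of this interval is therefore a finite union of annuli, which is dense in $\Sigma$ and disjoint from $R$. Each annulus has the form
\begin{equation*}
\{w\in\bC:0<\Re w<1\}/i\ell\bZ,\qquad \lambda=dw,
\end{equation*}
for some $\ell>0$. Since $x\circ\sigma=-x$, the involution $\sigma$ permutes the annuli. If it preserved one of them it would act there by $w\mapsto c-w$ with $\Re c=1$, and would have a fixed point outside $R$. So the annuli are exchanged in pairs, and their images in $X$ are disjoint cylinders of width one whose closures cover $X$. Now apply (F2).
\end{proof}

\subsection{The period map}

Let $U\subset Q^0(X)$ be a small open ball. The spectral curves form a smooth family over $U$, so we can identify their cohomology groups with each other. These identifications preserve $\langle-,-\rangle$ and $\Gamma$. We obtain maps
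\begin{equation*}
z\colon U\to H\otimes\bC,\quad z(q)=[\lambda],\qquad\qquad \Pi=\Re z\colon U\to H.
\end{equation*}
From now on we write $u(q)=\|q\|$, and view $\langle-,-\rangle$ as a constant 2-form $\omega$ on $H$.

\begin{lemma}[cf.\ \cite{DH,Dumas}]\label{kahler}
The function $u$ is smooth on $U$, the map $\Pi$ is a local diffeomorphism, and $dd^cu=-2\,\Pi^*(\omega)$.
\end{lemma}

\begin{proof}
Any class in $H_1(\Sigma,\bZ)$ is represented by a cycle avoiding $R$, and the image of this cycle in $X$ can be held fixed under small changes of $q$. Differentiating under the integral sign shows that $z$ is holomorphic, and that its derivative in the direction $\phi\in Q(X)$ is the class of
\begin{equation*}
\psi=p^*(\phi)/2\lambda.
\end{equation*}
This 1-form is holomorphic. Indeed, over a zero of $q$ the form $\lambda$ vanishes to order two and $p^*(\phi)$ to order at least two, while over a point of $P$ the form $\lambda$ is non-zero and $p^*(\phi)$ is regular. The map $\phi\mapsto\psi$ is injective, so for dimension reasons it is an isomorphism onto $H^0(\Sigma,\omega_\Sigma)^-$. Taking real parts identifies this space with $H$. Thus $\Pi$ is a local diffeomorphism.

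The area of $\Sigma$ in the metric $|\lambda|^2$ is $2u$, so
\begin{equation*}
u=\frac i4\int_\Sigma\lambda\wedge\bar\lambda=\frac i4\langle z,\bar z\rangle.
\end{equation*}
In particular $u$ is smooth. Given tangent vectors $\phi_1,\phi_2$, with corresponding forms $\psi_1,\psi_2$, we find
\begin{equation*}
dd^cu\,(\phi_1,\phi_2)=-\tfrac12\big(\langle\psi_1,\bar\psi_2\rangle+\langle\bar\psi_1,\psi_2\rangle\big).
\end{equation*}
Since the $\psi_j$ are holomorphic we have $\langle\psi_1,\psi_2\rangle=0$. The right-hand side is therefore equal to $-2\langle\Re\psi_1,\Re\psi_2\rangle$.
\end{proof}

\subsection{The Thurston measure in period co-ordinates}

Using (F1) we can transfer $\mu$ to a measure $F^*(\mu)$ on $Q(X)$.

\begin{prop}\label{density}
On the open set $Q^0(X)$ there is an equality of measures
\begin{equation*}
F^*(\mu)=\frac{2^{g-3N}}{N!}\,(dd^cu)^N.
\end{equation*}
\end{prop}

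\begin{proof}
The statement is local, so we can work on a ball $U$ which $\Pi$ maps diffeomorphically onto an open subset of $H$. Take $q\in U$ and $L>0$. Replacing $q$ by $L^2q$ leaves $\Sigma$ unchanged, and multiplies both $\lambda$ and $F(q)$ by $L$. Lemma \ref{integral} therefore shows that
\begin{equation*}
F(q)\in L^{-1}\MF(\bZ)\iff\Pi(q)\in L^{-1}\Gamma.
\end{equation*}
Letting $L\to\infty$ in \eqref{thurston}, we see that on $U$ the measure $F^*(\mu)$ is the pullback by $\Pi$ of the Lebesgue measure for which $\Gamma$ has covolume one. By \eqref{covol} this Lebesgue measure is $2^{g-2N}|\omega^N|/N!$. Lemma \ref{kahler} contributes a further factor of $2^{-N}$. No absolute value is needed in the final formula, because the norm $u$ is plurisubharmonic.
\end{proof}

\begin{remark}
The Thurston symplectic form corresponds, up to sign, to $\omega/2$, and for this form $\Gamma$ has covolume $2^{2g-3+n}$. This agrees with the ratio between the symplectic and integral normalisations of the Thurston measure found in \cite{AH1,MT}.
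\end{remark}

\section{Computation of the volume}\label{volume}

We now compute the Monge-Amp\`ere mass of the unit ball of a norm, and deduce our main result. We then apply it to the counting of curves and of lattice points.

\subsection{Monge-Amp\`ere measures}

Bedford and Taylor associate a positive Borel measure $(dd^cw)^N$ to any locally bounded plurisubharmonic function $w$ on $\bC^N$. We need three of its properties, for which we refer to \cite{BT} and \cite[Chapters 3--5]{Kli}.
\begin{itemize}
\item[(M1)] On an open set where $w$ is smooth, the measure is given by the $N$th exterior power of the form $dd^cw$.
\item[(M2)] Pluripolar sets, and in particular proper algebraic subsets, have measure zero.
\item[(M3)] If $w(z)-\log(1+|z|)$ is bounded, where $|z|$ is the Euclidean norm, then the total mass is $(2\pi)^N$.
\end{itemize}

\begin{prop}\label{mass}
Let $u$ be a norm on the complex vector space $\bC^N$. Suppose that $u$ is smooth outside a proper closed algebraic subset $\Delta$ which is invariant under rescaling and contains the origin. Then
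\begin{equation*}
\int_{\{u\leq1\}\setminus\Delta}(dd^cu)^N=(2\pi)^N.
\end{equation*}
\end{prop}

\begin{proof}
Put $w=\log(1+u)$. This function is continuous. It is also plurisubharmonic, since $1+u(z)$ is the value of a norm on $\bC\oplus\bC^N$ at the point $(1,z)$, and the logarithm of a norm is plurisubharmonic. All norms on $\bC^N$ are equivalent, so (M3) applies. Together with (M1) and (M2) it gives
\begin{equation}\label{total}
\int_{\bC^N\setminus\Delta}(dd^cw)^N=(2\pi)^N,
\end{equation}
where the integrand is now a smooth form.

For the rest of the proof we work on $\bC^N\setminus\Delta$. The function $t=\log u$ satisfies $t(sz)=\log|s|+t(z)$ for $s\in\bC^*$. Thus $dd^ct$ is pulled back from an open subset of $\bP^{N-1}$, and $(dd^ct)^N=0$. For any smooth function $\chi$ of one variable it follows that
\begin{equation*}
(dd^c\chi(t))^N=N\chi'(t)^{N-1}\chi''(t)\cdot\Theta,\qquad\Theta=dt\wedge d^ct\wedge(dd^ct)^{N-1}.
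\end{equation*}
Taking first $\chi(t)=e^t$ and then $\chi(t)=\log(1+e^t)$ gives
\begin{equation}\label{compare}
(dd^cu)^N=Nu^N\cdot\Theta,\qquad(dd^cw)^N=\frac{Nu^N}{(1+u)^{N+1}}\cdot\Theta=\frac{(dd^cu)^N}{(1+u)^{N+1}}.
\end{equation}

Let $V$ be the integral in the statement, which is finite by \eqref{total} and \eqref{compare}. By homogeneity, the positive measure $(dd^cu)^N$ gives mass $Vr^N$ to the set $\{u\leq r\}$. Substituting \eqref{compare} into \eqref{total} we obtain
\begin{equation*}
(2\pi)^N=V\int_0^\infty\frac{Nr^{N-1}}{(1+r)^{N+1}}\,dr=V\cdot\bigg[\Big(\frac r{1+r}\Big)^N\bigg]_0^\infty=V.\qedhere
\end{equation*}
\end{proof}

\subsection{The main result}

Recall the constant $\Lambda_{g,n}$ defined in \eqref{formula}.

\begin{thm}\label{main}
Let $X$ be a compact Riemann surface of genus $g$ with $n$ marked points, where $N=3g-3+n\geq1$. Then
\begin{equation*}
\mu\big\{F\in\MF:\Ext_X(F)\leq1\big\}=\frac{2^g}{N!}\Big(\frac\pi4\Big)^N.
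\end{equation*}
Equivalently, the number of multicurves of extremal length at most $L$ is asymptotic to $\Lambda_{g,n}L^N$.
\end{thm}

\begin{proof}
The two statements are equivalent by \eqref{count}, applied to the square-root of $\Ext_X$.

Suppose first that $(g,n)\neq(1,1)$. By (F1), (F3) and (F4), the left-hand side is the measure of $\{u\leq1\}\cap Q^0(X)$ with respect to $F^*(\mu)$. The norm $u$ is smooth on $Q^0(X)$ by Lemma \ref{kahler}, so Propositions \ref{density} and \ref{mass} evaluate this measure as
\begin{equation*}
\frac{2^{g-3N}}{N!}\cdot(2\pi)^N=\frac{2^g}{N!}\Big(\frac\pi4\Big)^N.
\end{equation*}

If $(g,n)=(1,1)$, write $X=\bC/(\bZ+\tau\bZ)$. Then $\MF=\bR^2/\{\pm1\}$, with integral points coming from $\bZ^2$, and the extremal length of $(a,b)$ is $|a+b\tau|^2/\Im\tau$. The unit ball of this quadratic form has area $\pi$. Dividing by the action of $\pm1$ gives $\pi/2=\Lambda_{1,1}$.
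\end{proof}

The proof does not assume that $\Lambda(X)$ is independent of $X$, so it also gives a new proof of the theorem of Dumas and Mirzakhani. For the Liouville measure of the Thurston symplectic form $\omega/2$, the volume of the ball is $(\pi/2)^N/N!$.

\begin{remark}
The case $(g,n)=(0,4)$ is covered by the general argument, and provides a check on the constants. Here $X$ is the quotient of a torus $\bC/(\bZ+\tau\bZ)$ by $\pm1$. A primitive lattice vector $v$ determines a single cylinder of circumference $|v|$ and area $\frac12\Im\tau$, whose core curve has extremal length $2|v|^2/\Im\tau$. The volume is therefore $\pi/4$, in agreement with \eqref{formula}.
\end{remark}

\subsection{Curves and lattice points}

Mirzakhani \cite{Mir1} proved that if the sum in \eqref{thurston} is restricted to the mapping class group orbit of a multicurve $\gamma$, then the limit is $f(\gamma)\cdot\mu$ for a computable frequency $f(\gamma)>0$. By Theorem \ref{main}, the number of multicurves in this orbit with extremal length at most $L$ is asymptotic to $f(\gamma)\Lambda_{g,n}L^N$. For a non-separating simple closed curve on a closed surface of genus two the frequency is $240/\pi^6$, see \cite{DGZZ}. So on every closed Riemann surface of genus two
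\begin{equation*}
\#\{\text{non-separating simple closed curves }\gamma:\Ext_X(\gamma)\leq L\}\sim\frac{5}{2\pi^3}\cdot L^3.
\end{equation*}

Now take $g\geq2$ and $n=0$, and put $h=6g-6$. Sending a quadratic differential to its vertical and horizontal foliations embeds the bundle of non-zero quadratic differentials over Teichm\"uller space in $\MF\times\MF$. The measure $\mu\times\mu$ then induces the Masur-Veech measure on differentials of unit area. Let $\mathbf m$ be its push-forward to the moduli space $\cM_g$, normalised as in \cite{ABEM}. The lattice point theorem \cite[Theorem 1.2]{ABEM}, in the form given in \cite{AH2}, states that for any two points $X,Y$ of Teichm\"uller space
\begin{equation}\label{abem}
\#\{\text{mapping classes }\varphi:d(X,\varphi Y)\leq R\}\sim c_g\,e^{hR},\qquad c_g=\frac{\Lambda(X)\Lambda(Y)}{h\cdot\mathbf m(\cM_g)},
\end{equation}
where $d$ is the Teichm\"uller distance.

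\begin{cor}\label{rational}
The coefficient in \eqref{abem} is given by
\begin{equation*}
c_g=\frac{1}{2^{10g-12}\,(6g-6)\,\big((3g-3)!\big)^2}\cdot\frac{\pi^{6g-6}}{\mathbf m(\cM_g)},
\end{equation*}
and is a rational number.
\end{cor}

\begin{proof}
The formula follows from Theorem \ref{main}. In period co-ordinates on the principal stratum, $\mu\times\mu$ is the Lebesgue measure normalised by the lattice $\Gamma\oplus i\Gamma$. This is commensurable with the lattice used in \cite{DGZZ} to define the Masur-Veech volume $\Vol(\cQ_g)$, so $\mathbf m(\cM_g)$ is a rational multiple of $\Vol(\cQ_g)$. Finally, $\Vol(\cQ_g)\in\bQ\cdot\pi^{6g-6}$ by \cite{DGZZ,Mir2}.
\end{proof}

Authors differ in how they restrict a measure to the locus of unit area, and in how they treat automorphisms. These choices change $\mathbf m(\cM_g)$ only by rational factors, so do not affect the second assertion.

\section{Lower bounds for other length functions}\label{bounds}

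In this section we compare extremal length with other notions of length, and so convert Theorem \ref{main} into explicit inequalities. For the flat metrics defined by quadratic differentials this comparison was made in \cite{SZ}, with $\Lambda_{g,0}$ left as an unknown constant.

\subsection{Riemannian metrics}

Let $\rho$ be a conformal metric on $X$ which is smooth outside a finite set, and has finite area $A$. For a simple closed curve $\gamma$, define $\ell_\rho(\gamma)$ to be the infimum of the lengths of its smooth representatives in $X\setminus P$ which avoid this finite set. Extend $\ell_\rho$ linearly to multicurves. The following is the classical length-area inequality.

\begin{lemma}\label{lengtharea}
Every multicurve $\gamma$ satisfies $\ell_\rho(\gamma)^2\leq A\cdot\Ext_X(\gamma)$.
\end{lemma}

\begin{proof}
Take $q$ with $F(q)=\gamma$, and write the length element of $\rho$ as $f\,|q|^{1/2}$. In each of the cylinders given by (F2), all but finitely many leaves have length at least $\ell_\rho$ of the core curve. Integrate across each cylinder, sum, and apply the Cauchy-Schwarz inequality:
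\begin{equation*}
\ell_\rho(\gamma)\leq\int_Xf\,|q|\leq\Big(\int_Xf^2\,|q|\Big)^{1/2}\|q\|^{1/2}=A^{1/2}\,\|q\|^{1/2}.
\end{equation*}
The result now follows from (F3).
\end{proof}

Every Riemannian metric on $S$ is conformal for some complex structure, and the volume in Theorem \ref{main} is the same for all of them. We therefore obtain a bound in terms of the area alone.

\begin{thm}\label{metrics}
For any metric $\rho$ as above,
\begin{equation*}
\liminf_{L\to\infty}\frac{\#\{\gamma\in\MF(\bZ):\ell_\rho(\gamma)\leq L\}}{L^{2N}}\geq\frac{2^g}{N!}\Big(\frac{\pi}{4A}\Big)^N.
\end{equation*}
\end{thm}

\begin{proof}
By Lemma \ref{lengtharea}, the set being counted contains every multicurve of extremal length at most $L^2/A$. Now use Theorem \ref{main}.
\end{proof}

On the torus this is the two-dimensional case of the inequality of Burago and Ivanov \cite{BI} for the unit ball of the stable norm, and flat metrics give equality.

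\subsection{Hyperbolic surfaces of large genus}

For the rest of the paper we take $g\geq2$ and $n=0$, so that $N=3g-3$. The length function $\ell_X$ of the hyperbolic metric on $X$ extends continuously to $\MF$, and Mirzakhani's function is $B(X)=\mu\{\ell_X\leq1\}$. Theorem \ref{metrics} with $A=4\pi(g-1)$, together with \eqref{count}, gives the inequality \eqref{Bintro}.

To see how good this bound is we compare it with the mean value $b_g/V_g$ of $B$. Here $V_g$ is the Weil-Petersson volume of $\cM_g$, and $b_g$ is the integral of $B$ against the Weil-Petersson measure. Making precise a result of Mirzakhani \cite{Mir2}, it is shown in \cite{DGZZ} that
\begin{equation}\label{bg}
\Vol(\cQ_g)=2\,(6g-6)\,(4g-4)!\;2^{4g-3}\cdot b_g.
\end{equation}
Theorems of Aggarwal \cite{Agg} and of Mirzakhani and Zograf \cite{MZ} state that as $g\to\infty$
\begin{equation}\label{asymptotics}
\Vol(\cQ_g)\sim\frac4\pi\Big(\frac83\Big)^{4g-4},\qquad V_g\sim\frac{C}{\sqrt g}\,(2g-3)!\,(4\pi^2)^{2g-3},
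\end{equation}
for a constant $C>0$. Let us set
\begin{equation*}
\beta(X)=g\cdot B(X)^{1/(6g-6)},\qquad\beta_-=\frac{(e/3)^{1/2}}{2^{11/6}}=0.2671\ldots,\qquad\beta_+=\frac{e}{(72\pi^2)^{1/3}}=0.3046\ldots
\end{equation*}

\begin{cor}\label{large}
Fix $\epsilon>0$. Then
\begin{itemize}
\item[(i)] for all sufficiently large $g$, every $X\in\cM_g$ satisfies $\beta(X)>\beta_--\epsilon$,
\item[(ii)] the Weil-Petersson probability that $\beta(X)>\beta_++\epsilon$ tends to zero as $g\to\infty$.
\end{itemize}
\end{cor}

\begin{proof}
Put $k=g-1$. By Stirling's formula, the $k$th root of the right-hand side of \eqref{Bintro} is asymptotic to $2^{-11}(e/3)^3k^{-6}=(\beta_-/k)^6$. This gives (i).

In the same way, \eqref{bg} and \eqref{asymptotics} give
\begin{equation*}
b_g^{1/k}\sim\Big(\frac e{3k}\Big)^4,\qquad V_g^{1/k}\sim\Big(\frac{8\pi^2k}e\Big)^2,\qquad\Big(\frac{b_g}{V_g}\Big)^{1/k}\sim\Big(\frac{\beta_+}k\Big)^6.
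\end{equation*}
So the mean value of $\beta^{6k}$ is $(\beta_++o(1))^{6k}$, and (ii) follows from Markov's inequality.
\end{proof}

The bound is also reasonable in low genus. For $g=2$ it reads $B(X)\geq1/6144$, whereas the values $\Vol(\cQ_2)=\pi^6/15$ and $V_2=43\pi^6/2160$ show that the mean of $B$ is $1/2752$.

\subsection{Geodesic currents}

We recall some facts from \cite{Bon}. The space of geodesic currents on $S$ is a cone with compact projectivisation. It contains $\MF$, and it contains the positive multiples of closed curves as a dense subset. Geometric intersection number extends to a continuous bilinear pairing $i(-,-)$ on this space. If $\alpha$ is a primitive closed curve with self-intersection number $k$, then $i(\alpha,\alpha)=2k$.

A current $\alpha$ is called filling if it pairs positively with every non-zero current. We then put
\begin{equation*}
B(\alpha)=\mu\big\{F\in\MF:i(\alpha,F)\leq1\big\}.
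\end{equation*}
This is the factor through which $\alpha$ enters the asymptotic count of its mapping class group orbit \cite{RS}. On a torus, the analogue of the product in the next result is a quarter of the Mahler volume of a planar convex body.

\begin{thm}\label{currents}
Every filling geodesic current $\alpha$ on a closed oriented surface of genus $g\geq2$ satisfies
\begin{equation*}
B(\alpha)\cdot i(\alpha,\alpha)^{3g-3}\geq\frac{\pi^{3g-3}}{2^{5g-6}\,(3g-3)!}.
\end{equation*}
\end{thm}

\begin{proof}
By compactness of the space of projective currents, the filling currents form an open set. Moreover, if $\alpha_j\to\alpha$ then $i(\alpha_j,F)/i(\alpha,F)\to1$ uniformly in $F\neq0$, so the left-hand side is continuous on this set. It is also unchanged by rescaling $\alpha$. We can therefore assume that $\alpha$ is a primitive filling closed curve, with $i(\alpha,\alpha)=2k$.

Represent $\alpha$ by a hyperbolic geodesic, perturbed slightly so that its self-intersections consist of $k$ transverse double points. The complementary regions are discs, and the dual cell decomposition of $S$ consists of $k$ quadrilaterals. This dual square complex was used in \cite{AGPS} to construct metrics adapted to a curve. Make each quadrilateral a unit square, with $\alpha$ running along its two mid-lines. We obtain a Riemann surface $X$ with a flat conformal metric $\rho$ of area $k$, which has cone points at the corners of the squares.

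Since $S$ is oriented, we can displace $\alpha$ a signed distance $t$ to its left, for $|t|<\tfrac12$, to obtain a homotopic closed curve $\alpha_t$. As $t$ varies these curves run exactly once through each interior horizontal or vertical segment of each square. Let $c$ be a smooth representative of a simple closed curve $\gamma$ which avoids the cone points. It is transverse to $\alpha_t$ for almost all $t$. Counting intersections with multiplicity, and writing $(x,y)$ for the co-ordinates in each square, we have
\begin{equation*}
i(\alpha,\gamma)\leq\int_{-1/2}^{1/2}\#(c\cap\alpha_t)\,dt=\int_c\big(|dx|+|dy|\big)\leq\sqrt2\cdot\operatorname{length}_\rho(c).
\end{equation*}
By linearity, $i(\alpha,\gamma)\leq\sqrt2\,\ell_\rho(\gamma)$ for all multicurves $\gamma$. The metric with length element $\sqrt2\,\rho$ has area $2k$. Applying Theorem \ref{metrics} to it, and using \eqref{count}, gives $B(\alpha)\geq\Lambda_{g,0}/(2k)^N$, as required.
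\end{proof}

We do not claim that the constant in Theorem \ref{currents} is optimal, but it is so up to an exponential factor. The Liouville current $\alpha$ of a hyperbolic surface $X$ satisfies $i(\alpha,-)=\ell_X$ and $i(\alpha,\alpha)=2\pi^2(g-1)$, which is $\pi/2$ times the area \cite{Bon}. Since $\tfrac\pi2(\beta_+/\beta_-)^2<2.05$, Corollary \ref{large} shows that for all large $g$ there are Liouville currents for which the two sides differ by a factor of less than $2.05^{3g-3}$.

\end{document}
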